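\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}^{m-1}}

\begin{document}

\title{Lower bounds for the discrepancy of balls with a prescribed radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove lower bounds of power type for (i) the discrepancy of $N$ points in a flat torus with respect to the translates of one ball, or of one smooth convex body with positive curvature, (ii) the discrepancy of $N$ points on a sphere with respect to caps of one radius, for every radius except that of a hemisphere, (iii) the number variance of a stationary point process at every large radius. No average over radii is taken. In dimension two the bounds in (i) and (ii) have order $N^{1/6}$.
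\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the number of points of a given set which lie in a ball of fixed size, as the centre of the ball varies. Let $m\ge2$, let $\Lambda$ be a lattice of full rank in $\R^m$, and let $M=\R^m/\Lambda$ have volume $|M|$. Points $x_1,\dots,x_N\in M$, not necessarily distinct, define a periodic set $X\subset\R^m$ with density $\lambda=N/|M|$. Points are always counted with multiplicity. The \emph{mean square discrepancy} with respect to the translates of a convex body $K$ is
\begin{equation*}
V(K)=\frac1{|M|}\int_Mdx\,\big(\#(X\cap(x+K))-\lambda|K|\big)^2.
\end{equation*}
For $k$ in the dual lattice $\Lambda^*=\{k:k\cdot\Lambda\subset2\pi\Z\}$ we put
\begin{equation*}
s_k=\Big|\frac1N\sum_{j=1}^Ne^{ik\cdot x_j}\Big|^2,\qquad
\chi_k=\int_Kdx\,e^{ik\cdot x}.
\end{equation*}
Parseval's identity gives
\begin{equation}\label{e1}
V(K)=\lambda^2\sum_{k\ne0}s_k|\chi_k|^2.
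\end{equation}

Let $\Lambda=\Z^m$, and let $B_r$ be a ball with radius $r$. The classical lower bound
\begin{equation}\label{e2}
\int_0^{1/2}dr\,V(B_r)\ge c(m)N^{1-1/m}
\end{equation}
is due to Beck \cite{B87} and Montgomery \cite{M}, after Schmidt \cite{S} had reached the exponent up to an arbitrarily small loss. Perturbed grids show that this order is attained \cite{CT}. The average over $r$ is needed in the proof because the Fourier transform of a ball has zeros. For $m=2$ Montgomery reduced the average to two radii, and showed in Chapter 6 of \cite{M} that
\begin{equation*}
V(B_{1/4})+V(B_{1/2})\ge cN^{1/2}.
\end{equation*}

What can be said for one radius is a long-standing question, see the discussions in \cite{BMS} and \cite{BGGM}. Beck \cite{B88} treated the different problem in which discs of a fixed radius are intersected with the unit square. For cubic grids, Parnovski and Sobolev \cite{PS} showed that one radius gives the order in \eqref{e2} if $m\not\equiv1\pmod4$, and that this fails if $m\equiv1\pmod4$. For arbitrary sets of points in $\R^2/\Z^2$, we know of no earlier lower bound for $V(B_r)$ which tends to infinity with $N$.

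The same question arises for points $x_1,\dots,x_N$ on the unit sphere $M=\Sp^m$. Here again $\lambda=N/|M|$. If $B(x;r)$ is the cap with centre $x$ and geodesic radius $r\in(0,\pi)$, then we put
\begin{equation*}
V(r)=\frac1{|M|}\int_Mdx\,\big(\#\{j:x_j\in B(x;r)\}-\lambda|B(x;r)|\big)^2.
\end{equation*}
The analogue of \eqref{e2} was proved in \cite{B84}. Bilyk, Mastrianni and Steinerberger \cite{BMS} showed that $V(r)\ge cN^{1-1/m}$ for certain rational multiples $r$ of $\pi$, provided that $m\not\equiv1\pmod4$. This was extended to two-point homogeneous spaces in \cite{BGGM}. For almost every $r$, Brandolini, Gariboldi and Gigante \cite{BGG2} obtained
\begin{equation}\label{e3}
V(r)\ge c(m,r,\epsilon)N^{1-3/m-\epsilon},\quad\epsilon>0,
\end{equation}
which gives no growth on $\Sp^2$ or $\Sp^3$. These results rest on arithmetic properties of $r$ which keep every frequency away from the zeros.

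We show that one radius forces growth of power type in every dimension, without arithmetic hypotheses.

\begin{definition}
A \emph{curved body} is a compact convex set in $\R^m$ with non-empty interior, whose boundary is $C^\infty$ and has positive Gauss curvature everywhere. For $m\ge2$ we put
\begin{equation*}
\beta(m)=\begin{cases}(m-1)/(m+1),&m\not\equiv1\pmod8,\\ (m-3)/(m-1),&m\equiv1\pmod8.\end{cases}
\end{equation*}
\end{definition}

\begin{theorem}\label{t1}
Let $K$ be a curved body in $\R^m$. There exists $c(K)>0$ such that, for every lattice $\Lambda$ and every $\Lambda$-periodic set with density $\lambda\ge1$,
\begin{equation*}
V(K)\ge c(K)\lambda^{\beta(m)}.
\end{equation*}
\end{theorem}

By scaling, any $N$ points in $\R^m/\Z^m$ satisfy $V(B_r)\ge c(m)(Nr^m)^{\beta(m)}$ whenever $Nr^m\ge1$. For $m=2$ there is therefore a disc with the prescribed radius $r$ in which the number of points differs from $\pi r^2N$ by at least $c(Nr^2)^{1/6}$.

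On the sphere one radius has to be excluded, since $V(\pi/2)=0$ for every centrally symmetric set of points. It is the only exception.

\begin{theorem}\label{t2}
Let $m\ge2$, and let $r\in(0,\pi)$, $r\ne\pi/2$. There exists $c(m,r)>0$ such that, for every $N\ge1$ and any $N$ points on $\Sp^m$,
\begin{equation*}
V(r)\ge c(m,r)N^{\beta(m)}.
\end{equation*}
\end{theorem}

We have $\beta(m)>1-3/m$ for all $m$, so Theorem \ref{t2} improves both the exponent and the set of radii in \eqref{e3}. The exponent $\beta(m)$ is smaller than $1-1/m$, and we do not determine the optimal exponent in either theorem.

As the constant in Theorem \ref{t1} does not depend on $\Lambda$, periodicity can be dropped.

\begin{corollary}\label{c1}
Let $K$ be a curved body in $\R^m$. There exists $c(K)>0$ such that the following hold for every $r\ge2$.

\noindent\textup{(i)} If $X\subset\R^m$ is locally finite then
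\begin{equation*}
\sup_{x\in\R^m}\big|\#(X\cap(x+rK))-|rK|\big|\ge c(K)r^{m\beta(m)/2}.
\end{equation*}

\noindent\textup{(ii)} If $X$ is a stationary point process in $\R^m$ with intensity $1$ then
\begin{equation*}
\Var\#(X\cap rK)\ge c(K)r^{m\beta(m)}.
\end{equation*}
\end{corollary}

The mechanism is easiest to see for the unit disc. The sum in \eqref{e1} is small only if the weights $s_k$ are concentrated near the zeros of the Bessel function $J_1(|k|)$. At the large zeros of $J_1$, the number $J_0(4|k|)$ is negative and of order $|k|^{-1/2}$. But a smoothed sum of $s_kJ_0(4|k|)$ counts pairs of points at distance about $4$, and so cannot be negative. Hence the weights with $|k|\le\rho$ which lie near the zeros can add up to only $O(\rho^{1/2})$. All the weights with $|k|\le\rho$ add up to at least $c\rho^2/\lambda$, and this is larger once $\rho$ is a large multiple of $\lambda^{2/3}$.

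This use of positivity is an argument of Delsarte type. The closest precedent known to us is Konyagin's bound \cite{K} for planar sets whose distances stay away from the integers. The phase of the Fourier transform of a convex body was exploited by Iosevich and Rudnev \cite{IR} in their work on orthogonal exponentials.

Section \ref{s2} collects the properties of the weights $s_k$ which follow from the heat equation (Proposition \ref{p1}). In Section \ref{s3} we construct positive operators adapted to the zeros (Lemma \ref{l1}), use them to bound sums of the weights from above (Lemma \ref{l2}, Lemma \ref{l3}), and deduce Theorem \ref{t1}. Section \ref{s4} contains the proofs of Theorem \ref{t2} and Corollary \ref{c1}.

\section{Heat content of a finite set of points}\label{s2}

In this section $M$ is either a flat torus or $\Sp^m$. Let $(\phi_k)$ be a basis of eigenfunctions of the Laplacian, orthonormal for the measure $|M|^{-1}dx$, with
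\begin{equation*}
-\Delta\phi_k=\tau_k^2\phi_k,\qquad\tau_k\ge0,\qquad\phi_0=1.
\end{equation*}
On the torus we take $\phi_k(x)=e^{ik\cdot x}$, so that $\tau_k=|k|$. On the sphere we take spherical harmonics. We put
\begin{equation*}
s_k=\Big|\frac1N\sum_{j=1}^N\phi_k(x_j)\Big|^2,\qquad\mu(\rho)=\sum_{\tau_k\le\rho}s_k.
\end{equation*}
The heat kernel of $M$ is $p(x,y;t)=|M|^{-1}\sum_ke^{-t\tau_k^2}\phi_k(x)\overline{\phi_k(y)}$. The \emph{heat content} of the set of points is
\begin{equation}\label{e4}
H(t)=\frac{|M|}{N^2}\sum_{i,j=1}^Np(x_i,x_j;t)=\sum_ks_ke^{-t\tau_k^2}.
\end{equation}

\begin{definition}
An \emph{averaging operator} is a bounded linear operator $A$ on $C(M)$ which preserves non-negativity, and which satisfies $A\phi_k=\gamma_k\phi_k$ with $\gamma_k\in\R$ for all $k$.
\end{definition}

The first inequality in (iii) below is the Cassels--Montgomery lemma, see \cite{M}, and \cite{BDS,BGG1} for manifolds. The absorption of the Gaussian tail in the proof of (ii) is the technique used by van den Berg and Gittins \cite{vdBG} for the heat content of open sets.

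\begin{proposition}\label{p1}
Let $t>0$, $\rho>0$ and $0<\rho_1\le\rho_2$.

\noindent\textup{(i)} The map $t\mapsto t^{m/2}H(t)$ is non-decreasing, and $H(t)\ge(4\pi t)^{-m/2}\lambda^{-1}$.

\noindent\textup{(ii)} $e^{-1}\mu(\rho)\le H(\rho^{-2})\le2(2m)^{m/2}\mu(\rho)$.

\noindent\textup{(iii)} $\mu(\rho)\ge\frac12(8\pi m)^{-m/2}\rho^m\lambda^{-1}$, and $\mu(\rho_2)\le2e(2m)^{m/2}(\rho_2/\rho_1)^m\mu(\rho_1)$.

\noindent\textup{(iv)} If $A$ is an averaging operator with eigenvalues $\gamma_k$ then
\begin{equation}\label{e5}
\sum_ks_k\gamma_ke^{-t\tau_k^2}=\frac{|M|}{N^2}\sum_{i,j=1}^N\big(Ap(\cdot,x_j;t)\big)(x_i)\ge0.
\end{equation}
\end{proposition}

\begin{proof}
(i) On a closed manifold with non-negative Ricci curvature, the inequality of Li and Yau \cite{LY} gives $\partial_t\log p\ge-m/(2t)$. So $t^{m/2}p(x,y;t)$ is non-decreasing in $t$. On the torus this is also clear from the expression of $p$ as a sum of Gaussians. Since $(4\pi t)^{m/2}p(x,x;t)\to1$ as $t\downarrow0$, we have $p(x,x;t)\ge(4\pi t)^{-m/2}$. The lower bound follows by keeping only the terms with $i=j$ in \eqref{e4}.

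(ii) The first inequality is immediate from \eqref{e4}. For the second, let $t=2m\rho^{-2}$. If $\tau_k>\rho$ then $e^{-t\tau_k^2}\le e^{-3m/2}e^{-t\tau_k^2/4}$. So (i) gives
\begin{equation*}
H(t)\le\mu(\rho)+e^{-3m/2}H(t/4)\le\mu(\rho)+2^me^{-3m/2}H(t).
\end{equation*}
Since $2^me^{-3m/2}\le\frac12$ and $H(t)$ is finite, $H(t)\le2\mu(\rho)$. By (i) again, $H(\rho^{-2})\le(2m)^{m/2}H(t)$.

(iii) Both inequalities follow by combining (i) and (ii).

(iv) The eigenfunction expansion of $p$ converges uniformly, so $A$ can be applied term by term. This gives the identity. Each term in the double sum is non-negative.
\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s3}

We write $V=V(K)$, and
\begin{equation*}
a=\frac{m-1}2,\qquad\alpha=\frac{(m-1)\pi}4.
\end{equation*}
The letters $c$ and $C$ denote positive constants which may change from line to line. These constants, and those implied by $O(\cdot)$, depend on $K$ only. In particular they do not depend on $\Lambda$ or on the points.

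We need the standard stationary phase formulae, see Section 7.7 of \cite{H}. Let $L$ be a curved body with support function $h_L$, and let $\kappa_L(\theta)$ be the Gauss curvature at the boundary point with outward unit normal $\theta$. For $\xi=\tau\theta$ with $\tau\ge1$, put
\begin{equation*}
E_L(\xi)=\kappa_L(\theta)^{-1/2}e^{i(h_L(\xi)-\alpha)}.
\end{equation*}
Then, uniformly in $\theta$ and with implied constants depending on $L$,
\begin{align}
\int_{\partial L}d\Hm(x)\,e^{ix\cdot\xi}&=(2\pi)^a\tau^{-a}\big(E_L(\xi)+\overline{E_L(-\xi)}\big)+O(\tau^{-a-1}),\label{e6}\\
\int_Ldx\,e^{ix\cdot\xi}&=-i(2\pi)^a\tau^{-a-1}\big(E_L(\xi)-\overline{E_L(-\xi)}\big)+O(\tau^{-a-2}).\label{e7}
\end{align}

The first lemma contains all the geometry that we use.

\begin{lemma}\label{l1}
Let $J\in\{1,2,3,4\}$. There exist $u_0>0$, depending on $K$ only, and averaging operators $A_u$, $0\le u\le u_0$, whose eigenvalues $\gamma_k(u)$ are continuous in $u$ and satisfy $|\gamma_k(u)|\le C$, such that \textup{(i)} and \textup{(ii)} hold.

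\noindent\textup{(i)} If $\tau_k\ge1$ then there are $b_k\in[c,C]$ and $w_k\in[c\tau_k,C\tau_k]$, independent of $u$, with
\begin{equation}\label{e8}
\big|\gamma_k(u)-b_k\tau_k^{-a}\cos\big((2J-1)\alpha+uw_k\big)\big|\le C\big(\tau_k|\chi_k|+\tau_k^{-a-1}\big).
\end{equation}

\noindent\textup{(ii)} $\big(A_0p(\cdot,y;\rho^{-2})\big)(x)\le C\rho\,p(x,y;2)$ for all $x,y\in M$ and $\rho\ge1$.

\noindent Moreover,

\noindent\textup{(iii)} $\mu(1)\le C(1+V\lambda^{-2})$.
\end{lemma}

\begin{proof}
The difference body $W=K-K$ is symmetric about the origin, and has support function $h_W(\xi)=h_K(\xi)+h_K(-\xi)$. This function is smooth for $\xi\ne0$, and its Hessian is positive definite on $\xi^\perp$. So $W$ is a curved body. We let $u_0=1$, $w_k=h_W(k)$, and
\begin{equation*}
(A_uf)(x)=(J+u)^a\int_{\partial W}d\Hm(z)\,f\big(x+(J+u)z\big).
\end{equation*}
These are averaging operators, and their eigenvalues are bounded and continuous in $u$.

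(i) By \eqref{e6} and the symmetry of $W$,
\begin{equation}\label{e9}
\gamma_k(u)=b_k\tau_k^{-a}\cos\big((J+u)w_k-\alpha\big)+O(\tau_k^{-a-1}),
\end{equation}
where $b_k=2(2\pi)^a\kappa_W(k/|k|)^{-1/2}$. For $P,Q>0$ and real $\psi$ we have
\begin{equation*}
|Pe^{i\psi}-Q|^2=(P-Q)^2+PQ|e^{i\psi}-1|^2.
\end{equation*}
The arguments of $E_K(k)$ and $\overline{E_K(-k)}$ differ by $w_k-2\alpha$. Hence \eqref{e7} gives
\begin{equation}\label{e10}
|e^{iw_k}-e^{2i\alpha}|\le C\big(\tau_k^{a+1}|\chi_k|+\tau_k^{-1}\big).
\end{equation}
Replacing $Jw_k$ by $2J\alpha$ changes the cosine in \eqref{e9} by at most
\begin{equation*}
|e^{iJw_k}-e^{2iJ\alpha}|\le J|e^{iw_k}-e^{2i\alpha}|.
\end{equation*}
So \eqref{e8} follows from \eqref{e9} and \eqref{e10}.

(ii) The heat kernel of $M$ is the periodisation of that of $\R^m$, so it suffices to prove the inequality in $\R^m$ with $y=0$. Let $t=\rho^{-2}\le1$. Since $W$ is bounded, we have for $z\in\partial W$,
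\begin{equation*}
e^{-|x+Jz|^2/(4t)}\le e^{-|x+Jz|^2/(16t)}e^{-3|x+Jz|^2/16}\le Ce^{-|x+Jz|^2/(16t)}e^{-|x|^2/8}.
\end{equation*}
A ball with radius $s$ contains at most $Cs^{m-1}$ of the area of $\partial W$. So the integral of $e^{-|x+Jz|^2/(16t)}$ over $\partial W$ is at most $Ct^{(m-1)/2}$. Multiplying by $J^a(4\pi t)^{-m/2}$ gives the bound $Ct^{-1/2}e^{-|x|^2/8}$, as required.

(iii) There is $\rho_0\in(0,1]$, depending on $K$ only, such that $|\chi_k|\ge|K|/2$ for $\tau_k\le\rho_0$. By \eqref{e1}, $\mu(\rho_0)\le1+4|K|^{-2}V\lambda^{-2}$. The assertion follows from Proposition \ref{p1}(iii).
\end{proof}

The rest of this section uses only \eqref{e1}, Proposition \ref{p1}, Lemma \ref{l1} and the bound $\lambda\ge c$. We put $\varepsilon=1$ if $m\equiv1\pmod8$, and $\varepsilon=0$ otherwise. We also put
\begin{equation*}
I(\rho)=\sum_ks_k(1+\tau_k)^{-a-1}e^{-\tau_k^2/\rho^2}.
\end{equation*}

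\begin{lemma}\label{l2}
For all $\rho\ge1$,
\begin{equation*}
\rho^{-a}\mu(\rho)\le C\big(\rho^\varepsilon\mu(1)+\rho^{a+2}V\lambda^{-2}+I(\rho)\big).
\end{equation*}
\end{lemma}

\begin{proof}
We first find real numbers $\Gamma_k$, which may depend on $\rho$, such that
\begin{equation}\label{e11}
\sum_ks_k\Gamma_ke^{-\tau_k^2/\rho^2}\ge-C\rho^\varepsilon\mu(1),
\end{equation}
and such that, for all $k$,
\begin{equation}\label{e12}
\Gamma_k\le-c\rho^{-a}\mathbf{1}_{\{\tau_k\le\rho\}}+C\tau_k|\chi_k|+C(1+\tau_k)^{-a-1}.
\end{equation}
In each of the three cases below $|\Gamma_k|\le C$. So \eqref{e12} holds for $\tau_k<1$ once its last constant is large enough, and we need only check it for $\tau_k\ge1$.

\emph{Case 1: $m$ is even, or $m\equiv5\pmod8$.} If $m$ is even we choose $J\in\{1,2,3,4\}$ with $(2J-1)(m-1)\equiv3\pmod8$. If $m\equiv5\pmod8$ we choose $J=1$. In both cases $\cos((2J-1)\alpha)\le-2^{-1/2}$. Let $\Gamma_k=\gamma_k(0)$. Then \eqref{e11} follows from \eqref{e5}, and \eqref{e12} follows from \eqref{e8}.

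\emph{Case 2: $m\equiv3\pmod4$.} We choose $J\in\{1,2\}$ with $(2J-1)\alpha\equiv\pi/2\pmod{2\pi}$. Fix a constant $u_1\in(0,u_0]$ such that $u_1w_k\le\tau_k$ whenever $\tau_k\ge1$. Let $v=u_1/\rho$, and
\begin{equation*}
\Gamma_k=\frac1v\int_0^vdu\,\gamma_k(u).
\end{equation*}
Averaging \eqref{e5} over $u$ gives \eqref{e11}. The average of the main term in \eqref{e8} is
\begin{equation*}
-b_k\tau_k^{-a}\,\frac{1-\cos(vw_k)}{vw_k},
\end{equation*}
which is never positive. If $1\le\tau_k\le\rho$ then $vw_k\le1$, and this expression is at most $-c\tau_k^{1-a}\rho^{-1}$. Since $a\ge1$, it is at most $-c\rho^{-a}$. This gives \eqref{e12}.

\emph{Case 3: $m\equiv1\pmod8$.} Here $\cos\alpha=1$. We choose $J=1$ and $\Gamma_k=-\gamma_k(0)$. Then \eqref{e12} follows from \eqref{e8}. By the identity in \eqref{e5}, Lemma \ref{l1}(ii) and Proposition \ref{p1}(ii),
\begin{equation*}
\sum_ks_k\gamma_k(0)e^{-\tau_k^2/\rho^2}\le C\rho H(2)\le C\rho H(1)\le C\rho\mu(1),
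\end{equation*}
which is \eqref{e11}.

Substituting \eqref{e12} in \eqref{e11}, we obtain in all cases
\begin{equation}\label{e13}
\rho^{-a}\mu(\rho)\le C\Big(\rho^\varepsilon\mu(1)+I(\rho)+\sum_{k\ne0}s_k\tau_k|\chi_k|e^{-\tau_k^2/\rho^2}\Big).
\end{equation}
We have $\tau^2e^{-\tau^2/\rho^2}\le\rho^2$. So by the Cauchy--Schwarz inequality, \eqref{e1} and Proposition \ref{p1}(ii), the last sum is at most
\begin{equation*}
(V\lambda^{-2})^{1/2}\rho H(\rho^{-2})^{1/2}\le C\big(\rho^{-a}\mu(\rho)\big)^{1/2}\big(\rho^{a+2}V\lambda^{-2}\big)^{1/2}.
\end{equation*}
By the inequality of arithmetic and geometric means, the factor containing $\mu(\rho)$ can be absorbed in the left-hand side of \eqref{e13}.
\end{proof}

The term $I(\rho)$ comes from the remainders in the asymptotic formulae. We remove it by iteration.

\begin{lemma}\label{l3}
If $\rho=2^i$ with $i\in\{0,1,2,\dots\}$ then
\begin{equation*}
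\mu(\rho)\le C\rho^a\big(\rho^\varepsilon+\rho^{a+2}V\lambda^{-2}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Put $y_i=2^{-ia}\mu(2^i)$ and $z_i=2^{i\varepsilon}+2^{i(a+2)}V\lambda^{-2}$. By Lemma \ref{l1}(iii), $2^{i\varepsilon}\mu(1)\le Cz_i$. For $i\ge1$ we split $I(2^i)$ into dyadic ranges of $\tau_k$, and use Proposition \ref{p1}(ii) and (iii). This gives
\begin{align*}
I(2^i)&\le\mu(1)+\sum_{l=0}^{i-1}2^{-l(a+1)}\mu(2^{l+1})+2^{-i(a+1)}H(4^{-i})\\
&\le C\sum_{l=0}^{i-1}2^{-l}y_l.
\end{align*}
The sequence $(z_i)$ is non-decreasing. So Lemma \ref{l2} yields a constant $C_1$ such that, for all $i\ge0$,
\begin{equation*}
\frac{y_i}{z_i}\le C_1+C_1\sum_{l=0}^{i-1}2^{-l}\frac{y_l}{z_l}.
\end{equation*}
By induction, $y_i/z_i\le C_1\prod_{l=0}^{i-1}(1+C_12^{-l})\le C_1e^{2C_1}$.
\end{proof}

We now compare Lemma \ref{l3} with the lower bound for $\mu$ in Proposition \ref{p1}(iii). Since $m-a=a+1$, there is a constant $C_2$ such that
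\begin{equation}\label{e14}
\rho^{a+1}\lambda^{-1}\le C_2\big(\rho^\varepsilon+\rho^{a+2}V\lambda^{-2}\big),\quad\rho=1,2,4,\dots.
\end{equation}
Let $\rho$ be the least of these values for which $\rho^{a+1-\varepsilon}\ge2C_2\lambda$. Then $C_2\rho^\varepsilon$ is at most half of the left-hand side of \eqref{e14}, and so
\begin{equation*}
V\ge\frac{\lambda}{2C_2\rho}.
\end{equation*}
As $\lambda\ge c$, we have $\rho\le C\lambda^{1/(a+1-\varepsilon)}$. Finally $1-(a+1-\varepsilon)^{-1}=\beta(m)$. This proves Theorem \ref{t1}.\hfill$\Box$

\section{Proofs of Theorem \ref{t2} and Corollary \ref{c1}}\label{s4}

\noindent\emph{Proof of Theorem \ref{t2}.} Passing to complements shows that $V(r)=V(\pi-r)$. So we may assume that $0<r<\pi/2$. Constants now depend on $m$ and $r$, and $\lambda\ge|\Sp^m|^{-1}$. It suffices to establish \eqref{e1} and Lemma \ref{l1} on the sphere, with $V=V(r)$, since the rest of Section \ref{s3} then applies unchanged.

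Let $Q_{n,m}$ be the Jacobi polynomial of degree $n$ with both parameters equal to $(m-2)/2$, normalised by $Q_{n,m}(1)=1$. Darboux's formula (Theorem 8.21.8 in \cite{Sz}) states that, for some $b(m)>0$,
\begin{equation}\label{e15}
Q_{n,m}(\cos R)=b(m)(n\sin R)^{-a}\cos\big((n+a)R-\alpha\big)+O(n^{-a-1}),\quad n\ge1,
\end{equation}
uniformly for $R$ in compact subsets of $(0,\pi)$. We have $Q_{n,m}(-x)=(-1)^nQ_{n,m}(x)$ and $a\pi=2\alpha$. It follows that for every integer $q\ge0$,
\begin{equation}\label{e16}
|\sin R|^aQ_{n,m}(\cos R)=b(m)n^{-a}\cos\big((n+a)R-(2q+1)\alpha\big)+O(n^{-a-1}),
\end{equation}
uniformly for $R$ in compact subsets of $(q\pi,(q+1)\pi)$.

Let $\phi_k$ have degree $n$, so that $\tau_k^2=n(n+m-1)$. For $R\in\R$ let $(T_Rf)(x)$ be the mean of $f(x\cos R+y\sin R)$ over the unit vectors $y$ orthogonal to $x$. By the Funk--Hecke formula, $T_R\phi_k=Q_{n,m}(\cos R)\phi_k$. Hence $\int_{B(x;r)}\phi_k=\chi_k\phi_k(x)$, where for $n\ge1$
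\begin{align*}
\chi_k&=|\Sp^{m-1}|\int_0^rdR\,(\sin R)^{m-1}Q_{n,m}(\cos R)\\
&=m^{-1}|\Sp^{m-1}|(\sin r)^mQ_{n-1,m+2}(\cos r).
\end{align*}
The second equality is a consequence of Rodrigues' formula, (4.3.1) in \cite{Sz}. With these $\chi_k$, Parseval's identity gives \eqref{e1}. By \eqref{e15} in dimension $m+2$,
\begin{equation*}
\chi_k=b'n^{-a-1}\sin\big((n+a)r-\alpha\big)+O(n^{-a-2}),
\end{equation*}
where $b'=b'(m,r)>0$. So \eqref{e10} holds with $w_k=2r(n+a)$.

Let $J\in\{1,2,3,4\}$ and $\delta=1-2r/\pi$. Since $0<\delta<1$, there is a positive integer $j$ with $J-1<j\delta<J$. This is where $r\ne\pi/2$ is needed. With $q=j-J$ we have
\begin{equation*}
q\pi<2rj<(q+1)\pi.
\end{equation*}
Choose $u_0>0$ such that $R(u)=2r(j+u)$ lies in $(q\pi,(q+1)\pi)$ for $0\le u\le u_0$, and let
\begin{equation*}
A_u=|\sin R(u)|^aT_{R(u)}.
\end{equation*}
These are averaging operators, with eigenvalues which are continuous in $u$ and bounded by $1$. By \eqref{e16}, for $n\ge1$,
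\begin{equation*}
\gamma_k(u)=b_k\tau_k^{-a}\cos\big((j+u)w_k-(2q+1)\alpha\big)+O(\tau_k^{-a-1}),
\end{equation*}
where $b_k=b(m)(\tau_k/n)^a$. As before, we use \eqref{e10} to replace $jw_k$ by $2j\alpha$. Since $2j-(2q+1)=2J-1$, this gives \eqref{e8}, which is part (i) of Lemma \ref{l1}.

For part (ii) we use the Gaussian bound of \cite{LY},
\begin{equation*}
p(x,y;t)\le Ct^{-m/2}e^{-\dist(x,y)^2/(5t)},\quad0<t\le1.
\end{equation*}
The operator $A_0$ is a multiple of the mean over a geodesic sphere of fixed radius and of dimension $m-1$. Hence $(A_0p(\cdot,y;t))(x)\le Ct^{-1/2}$. Since $p(x,y;2)\ge c$, part (ii) follows. Part (iii) holds because $\tau_k>1$ for $k\ne0$, so that $\mu(1)=1$.\hfill$\Box$

\medskip

\noindent\emph{Proof of Corollary \ref{c1}.} Let $Z$ be a periodic set, possibly empty, with density $\lambda$, and let $r\ge2$. Then
\begin{equation}\label{e17}
\frac1{|M|}\int_Mdx\,\big(\#(Z\cap(x+K))-r^m|K|\big)^2=V(K)+(\lambda-r^m)^2|K|^2\ge cr^{m\beta(m)}.
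\end{equation}
Indeed, if $\lambda\ge r^m/2$ then we apply Theorem \ref{t1}, and otherwise the second term is at least $r^{2m}|K|^2/4$.

We may assume that the supremum in (i), or the variance in (ii), is finite. Let $Y=r^{-1}X$. For large $L$ let
\begin{equation*}
Z=\big(Y\cap[0,L)^m\big)+L\Z^m.
\end{equation*}
For all $x\in[0,L)^m$, apart from a proportion $O(L^{-1})$, the set $x+K$ lies in $[0,L)^m$. For such $x$ it contains the same points of $Z$ as of $Y$. For the remaining $x$ it meets at most $2^m$ period cubes, so $\#(Z\cap(x+K))$ is at most a sum of $2^m$ numbers of the form $\#(Y\cap(x'+K))$. In case (i) these numbers are bounded. In case (ii) their second moments are bounded, by stationarity.

It follows that in case (i) the left-hand side of \eqref{e17} is at most the square of the supremum plus $o(1)$ as $L\to\infty$. In case (ii) its expectation is at most $\Var\#(X\cap rK)+o(1)$. Letting $L\to\infty$ proves both assertions.\hfill$\Box$

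\end{document}
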